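\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{Theorem}{Theorem}
\numberwithin{equation}{section}

\newcommand\pa{\partial}
\newcommand\bbR{\mathbb R}
\newcommand\bbS{\mathbb S}
\newcommand\cW{\mathcal W}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\Rm{\operatorname{Rm}}
\newcommand\Vol{\operatorname{Vol}}
\newcommand\Area{\operatorname{Area}}
\newcommand\supp{\operatorname{supp}}
\newcommand\tr{\operatorname{tr}}

\begin{document}
\title{Complete Riemannian metrics with no complete Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every noncompact manifold of dimension at least three carries a complete metric from which no complete Ricci flow starts, even for a short time. In particular, this proves, in the class of complete solutions, Topping's conjecture on a chain of three-spheres with thinner and thinner necks. There are examples with positive Ricci curvature from dimension four on, and non-collapsed examples with Ricci curvature bounded below from dimension five on. The proof uses a version of Perelman's pseudolocality theorem which assumes neither bounded curvature nor completeness.
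\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

By a theorem of Shi \cite{Shi}, a complete metric $g_0$ of bounded curvature is the initial value of a solution of the Ricci flow
\[
\frac{\pa g}{\pa t}=-2\Ric(g),\qquad g(0)=g_0,
\]
which is \emph{complete}, meaning that each $g(t)$ is complete. Chen and Zhu \cite{CZ} proved that this is the only solution of bounded curvature. The curvature bound in Shi's theorem has since been replaced by many other hypotheses. These include $C^0$-closeness to a metric of bounded curvature \cite{Sim02,KoL}, nonnegative complex sectional curvature \cite{CRW}, and non-collapsing together with a lower bound on the curvature operator \cite{BCRW} or, in dimension three, on the Ricci curvature \cite{Hoc,ST}. On surfaces no hypothesis is needed: every complete metric has a complete Ricci flow \cite{GT}, and only one \cite{Top15}.

In higher dimensions, one expects the geometry at infinity to obstruct existence. The standard candidate, described by Topping in \cite{Top14} and stated as a conjecture in \cite[Example~4]{Top20}, is a metric on $\bbR\times\bbS^2$ made of a chain of three-spheres joined by necks whose radii tend to zero. Each neck ought to pinch, and the pinching times accumulate at $t=0$. The difficulty is that a hypothetical solution has unbounded curvature and need not be symmetric, so that nothing obviously forces it to behave as the necks suggest. Topping points out that a proof would require something like a pseudolocality theorem valid for unbounded curvature.

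Perelman's pseudolocality theorem \cite{Per} was extended to complete flows of bounded curvature by Chau, Tam and Yu \cite{CTY}, and recast in terms of local entropy by Wang \cite{WanA,WanB}. Without curvature bounds, there are results of Chen \cite{Che} and Simon \cite{Sim13} in dimensions two and three, and of Cheng and Zhang \cite{ChZ} under a completeness assumption on $\cL$-geodesics. The closest work is the recent paper of Huang and Peng \cite{HP}. They prove that Perelman's entropy is monotone along complete flows whose initial scalar curvature is bounded below. They deduce pseudolocality when the Ricci curvature and the injectivity radius of $g_0$ are bounded below on the whole manifold. This last hypothesis excludes necks of arbitrarily small radius.

Our main result settles the existence question negatively in every dimension $n\ge3$. The detailed statements are Corollary~\ref{chain} and Theorem~\ref{examples}.

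\begin{Theorem}\label{A}
Every noncompact manifold of dimension $n\ge3$ carries a smooth complete metric which is not the initial value of a complete Ricci flow on any interval $[0,T]$, $T>0$. Topping's chain of spheres is such a metric. There are also such metrics
\begin{itemize}
\item on $\bbR^n$, $n\ge3$, with uniformly positive scalar curvature and with curvature operator bounded below;
\item on $\bbR^2\times\bbS^{n-2}$, $n\ge4$, with positive Ricci curvature;
\item on $\bbR^3\times\bbS^{n-3}$, $n\ge5$, with $\Ric\ge-1$ and a positive lower bound on the volume of unit balls.
\end{itemize}
\end{Theorem}

Thus non-collapsing cannot be dropped from the existence theorems of \cite{BCRW,Hoc,ST}, and the theorem of \cite{Hoc,ST} is false in dimensions $n\ge5$. To control the flow on the thick parts of these metrics, we prove the following estimate; see Theorem~\ref{pseudo} for the detailed statement.

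\begin{Theorem}\label{B}
Perelman's pseudolocality theorem, at a point $x_0$ and a scale $r$, holds for every smooth Ricci flow for which the balls $B_{g(t)}(x_0,r)$ are relatively compact.
\end{Theorem}

Our weighted decay estimate is in the spirit of Rochon's work on the polyhomogeneity of asymptotically complex hyperbolic metrics along the Ricci flow \cite{Roc}. There, the behaviour of the flow at infinity is first predicted by an ordinary differential equation. The prediction is then confirmed by a decay estimate for linear parabolic equations, obtained by conjugating with a power of a boundary defining function $\rho$ \cite[Corollaire~2.5]{Roc}.

In our case, the prediction is that the scalar curvature of a neck blows up as the solutions of $y'=\frac2ny^2$ do. Nothing is known about the flow near infinity, so we introduce an artificial boundary $\{\rho=0\}$ at finite distance. Conjugating the heat operator by $\rho^N$ now creates terms of size $\rho^{-2}$. We absorb them in a potential $V\approx k\rho^{-2}$, and this restores decay to any prescribed order at the boundary. The new observation is that Perelman's entropy formula survives the addition of $V$. After a correction, the derivatives of $V$ enter it only through $(\pa_t-\Delta)V$, which is bounded on the right side when $\rho$ is built from the distance function. This gives Theorem~\ref{B}. A topological argument then finds a point at which the predicted blow-up must take place.

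We stress that Theorem~\ref{A} concerns complete solutions, the class in which the problem is well posed on surfaces. No curvature bound or symmetry is imposed on them, but we claim nothing about solutions that become incomplete. We also leave open whether the last item of Theorem~\ref{A} has a counterpart in dimension four.

The paper has four sections. In \S\ref{s1}, we review the facts we need about distance functions and entropy. The decay estimate is proved in \S\ref{s2}. It is used in \S\ref{s3} to localize the entropy and to prove Theorem~\ref{B}. In \S\ref{s4}, we bound the lifespan of a complete flow from above and deduce Theorem~\ref{A}.

\section{Review of distance functions and entropy}\label{s1}

Manifolds are connected, without boundary and of dimension $n\ge2$. A Ricci flow on $[0,T]$ is smooth on $M\times[0,T]$. It is not assumed complete unless we say so. We write $R$ for the scalar curvature and $B_t(x,r)$ for the balls of $g(t)$, and we normalize $|\Rm|$ so that $\Ric\le(n-1)|\Rm|$. Integrals over $M$ use the volume form of $g(t)$. We set
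\[
\Box=\pa_t-\Delta,\qquad \Box^*=-\pa_t-\Delta+R,
\]
so that $\frac{d}{dt}\int ab=\int(b\,\Box a-a\,\Box^*b)$ when $a$ has compact support. For a locally Lipschitz function $a$, the inequality $\Box a\ge b$ holds \emph{weakly} if
\[
\iint\big(\psi\,\pa_ta+\langle\nabla\psi,\nabla a\rangle\big)\ge\iint\psi b
\]
for all compactly supported Lipschitz functions $\psi\ge0$.

Fix $x_0\in M$, put $d(x,t)=d_{g(t)}(x_0,x)$, and suppose that
\begin{equation}\label{compact}
B_t(x_0,r)\ \text{is relatively compact for every } t\in[0,T].
\end{equation}
On the closure of $B_t(x_0,r)$, the metrics $g(s)$ converge smoothly to $g(t)$ as $s\to t$. Hence, for $r'<r$, the ball $B_s(x_0,r')$ lies in $B_t(x_0,r)$ for all $s$ near $t$. It follows that $\{d\le r'\}$ is compact in $M\times[0,T]$ and that $d$ is locally Lipschitz on $\{d<r\}$.

\begin{lemma}[{Perelman \cite[Lemma~8.3]{Per}, see also \cite[\S27]{KL}}]\label{dist}
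Assume \eqref{compact}. Let $d(x,t)<r$, and suppose that $\Ric\le(n-1)\ell^{-2}$ on $B_t(x_0,\ell)$.
\begin{enumerate}
\item[(a)] If $d(x,t)>\ell$, then $\Box d\ge-2n/\ell$ at $(x,t)$, in the sense of smooth upper barriers.
\item[(b)] If $\Ric\le(n-1)\ell^{-2}$ on $B_t(x,\ell)$ as well, then $\pa_td\ge-4n/\ell$ at $(x,t)$, whenever this derivative exists.
\end{enumerate}
\end{lemma}

The proof uses only the second variation of a minimizing geodesic from $x_0$ to $x$, and such a geodesic exists by \eqref{compact}. Away from $x_0$, the function $d$ is locally semiconcave in $x$. So the singular part of $\Delta d$ is nonpositive, and the inequality in (a) also holds weakly.

\begin{lemma}\label{cutoff}
There is an absolute constant $C_0$ with the following property. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] \eqref{compact} is satisfied, $T\le(r/48n)^2$, and $\Ric\le(n-1)/t$ on $B_t(x_0,\sqrt t)$ for $0<t\le T$;
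\item[(b)] the flow is complete and $r$ is large enough, depending on the flow.
\end{enumerate}
Then there is a compactly supported Lipschitz function $\rho:M\times[0,T]\to[0,1]$, equal to $1$ on $\{d\le r/4\}$ and to $0$ on $\{d\ge r/2\}$, such that
\[
|\nabla\rho|\le C_0r^{-1},\qquad \Box\rho\le C_0r^{-2},
\]
both weakly and in the sense of lower barriers.
\end{lemma}

\begin{proof}
By compactness, if $\ell_0>0$ is small, then $\Ric\le(n-1)\ell_0^{-2}$ on $B_t(x_0,\ell_0)$ for all $t$. Put $\ell(t)=\max(\sqrt t,\ell_0)$ in case (a) and $\ell(t)=\ell_0$ in case (b). In both cases, $\ell<r/4$ and $2n\int_0^T\ell^{-1}\le r/12$. Let $\zeta$ be a smooth nonincreasing function, equal to $1$ on $(-\infty,1/3]$ and to $0$ on $[1/2,\infty)$. By Lemma~\ref{dist}(a), we can take
\[
\rho=\zeta\Big(\frac1r\Big(d+2n\int_0^t\ell^{-1}\Big)\Big).\qedhere
\]
\end{proof}

The next maximum principle is essentially due to Chen \cite{Che}; see also \cite[\S2]{HP}.

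\begin{lemma}\label{max}
Let $g(t)$, $t\in[0,T]$, be a complete Ricci flow. Let $Z$ be continuous on $M\times[0,T]$, with $Z(\cdot,0)\le0$. Suppose that on $\{Z>0\}$ it is smooth and satisfies $\Box Z\le aZ-bZ^2$, for constants $a\ge0$ and $b>0$. Then $Z\le0$.
\end{lemma}

\begin{proof}
Replacing $Z$ by $e^{-at}Z$, we may assume $a=0$. Take $\rho$ from Lemma~\ref{cutoff}(b). At a positive maximum of $\rho^2Z$, after replacing $\rho$ by a lower barrier, we have $\rho\nabla Z=-2Z\nabla\rho$ and
\[
0\le\Box(\rho^2Z)\le-b\rho^2Z^2+(2\rho\,\Box\rho+6|\nabla\rho|^2)Z.
\]
Hence $\rho^2Z\le(2C_0+6C_0^2)/(br^2)$ everywhere. Now let $r\to\infty$.
\end{proof}

For $\tau>0$ and a compactly supported Lipschitz function $\varphi$, Perelman's entropy is
\[
\cW(g,\varphi,\tau)=\int\Big(\tau\big(4|\nabla\varphi|^2+R\varphi^2\big)-\varphi^2\log\varphi^2-\big(n+\tfrac n2\log(4\pi\tau)\big)\varphi^2\Big).
\]
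For an open set $U$, we denote by $\mu(U,g,\tau)$ its infimum over all $\varphi\in C_c^\infty(U)$ with $\int\varphi^2=1$.

\begin{definition}
A relatively compact ball $B_g(x,r)$ is \textbf{$\delta$-regular} if $R\ge-r^{-2}$ on it and every smooth compact domain $\Omega$ in it satisfies
\[
\Area(\pa\Omega)^n\ge(1-\delta)\,n^n\omega_n\Vol(\Omega)^{n-1},
\]
where $\omega_n$ is the volume of the Euclidean unit ball.
\end{definition}

On such a ball, the Euclidean symmetrization $\varphi^*$ of $|\varphi|$ satisfies $\int|\nabla\varphi|^2\ge(1-\delta)^{2/n}\int|\nabla\varphi^*|^2$. The Euclidean logarithmic Sobolev inequality, with parameter $(1-\delta)^{2/n}\tau$, therefore gives, as in \cite[\S10.1]{Per},
\begin{equation}\label{lsi}
\mu\big(B_g(x,r),g,\tau\big)\ge\log(1-\delta)-\tau r^{-2}.
\end{equation}
Finally, we recall the equality case of Perelman's monotonicity formula.

\begin{lemma}\label{rigid}
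Let $g(t)$, $t\in(-a,0]$, be a complete Ricci flow of bounded curvature. If $\mu(M,g(t),-t)\ge0$ for all $t<0$, then the flow is flat.
\end{lemma}

\begin{proof}
Put $\tau=-t$, and let $u=(4\pi\tau)^{-n/2}e^{-f}$ be a conjugate heat kernel based at time $0$. For complete flows of bounded curvature, $|\nabla\sqrt u|^2$ and $u\log u$ are integrable, and
\[
\cW(g(t),\sqrt u,\tau)=-\int_t^0\!\!\int2\tau\Big|\Ric+\nabla^2f-\frac g{2\tau}\Big|^2u;
\]
see \cite[\S9]{Per} and \cite{CTY}. Cutting off $\sqrt u$ shows that the left side is nonnegative. So $\Ric+\nabla^2f=g/2\tau$, and the flow is a gradient shrinking soliton with singular time $0$. Thus $\tau\sup_M|\Rm|$ is constant. Since the curvature stays bounded as $\tau\to0$, this constant is zero.
\end{proof}

\section{Decay of solutions of heat equations with an inverse square potential}\label{s2}

In this section, $\widehat M$ is a closed $n$-manifold with an arbitrary smooth family of metrics $g(t)$, $t\in[0,T]$. In the definition of $\Box^*$, we replace $R$ by $-\frac12\tr_g\pa_tg$, so that $\Box^*$ is still the adjoint of $\Box$. Let $\rho:\widehat M\times[0,T]\to[0,1]$ be a Lipschitz function with
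\[
|\nabla\rho|\le C_0,\qquad \Box\rho\le C_0\quad\text{weakly}.
\]
It plays the role of a boundary defining function. For $\lambda\in(0,1]$, put $\rho_\lambda=\rho+\lambda$. Since $\rho_\lambda\le2$, the chain rule gives, for $p>0$, the weak inequality
\begin{equation}\label{power}
\Box\rho_\lambda^{-p}=-p\rho_\lambda^{-p-1}\Box\rho-p(p+1)\rho_\lambda^{-p-2}|\nabla\rho|^2\ge-k_p\,\rho_\lambda^{-p-2},
\end{equation}
where $k_p=2pC_0+p(p+1)C_0^2$. We set
\begin{equation}\label{V}
N=n+4,\qquad V=k_N\,\rho_\lambda^{-2},
\end{equation}
and consider the two adjoint equations
\begin{equation}\label{eqs}
(\Box+V)h=0,\qquad (\Box^*+V)u=0.
\end{equation}
The first is solved forward from $t=0$ and the second backward from $t=T$. Since $V$ is Lipschitz, data in $C^{2,\alpha}$ give solutions in the parabolic H\"older space $C^{2,\alpha}$.

\begin{proposition}\label{decay}
Let $h$ and $u$ solve \eqref{eqs}, with $\rho(\cdot,0)^2\le h(\cdot,0)\le1$ and $u(\cdot,T)>0$. Then:
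\begin{enumerate}
\item[(a)] $0\le h\le1$ and $h\ge\rho^2-(2C_0+k_N)t$;
\item[(b)] $u>0$, the integral $\int hu$ is constant, and $\int u$ and $\int\rho_\lambda^{-N}u$ are nondecreasing in $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\Box\rho^2\le2C_0$ and $V\rho^2\le k_N$. So $\rho^2-(2C_0+k_N)t$ is a weak subsolution for $\Box+V$. The maximum principle gives (a) and the positivity of $u$. For a Lipschitz function $\psi$, we have, for almost every $t$,
\[
\frac d{dt}\int\psi u=\int\big(u\,\pa_t\psi+\langle\nabla u,\nabla\psi\rangle+V\psi u\big).
\]
Take $\psi=h$, $\psi=1$ and $\psi=\rho_\lambda^{-N}$ in turn. In the last case, $(\Box+V)\psi\ge0$ by \eqref{power} and \eqref{V}.
\end{proof}

The weighted bound in (b) gives pointwise decay beyond the boundary.

\begin{corollary}\label{pointwise}
Let $Q$ be a compact subset of an open set $O\subset\widehat M$, and suppose that $\rho=0$ on $O\times[0,T]$. In Proposition~\ref{decay}, suppose also that $\int\rho_\lambda^{-N}u\le3$ at time $T$, that $h(\cdot,0)=0$ on $O$, and that $u(\cdot,T)$ is equal on $O$ to a constant at most $\lambda^N$. Then, for small $\lambda$, we have on $Q\times[0,T]$
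\[
\lambda^{-2}u+|\nabla^2u|+\frac{|\nabla u|^2}u\le C'\lambda^2,\qquad |\nabla h|\le C'\lambda^{-1},
\]
where $C'$ depends only on $Q$, $O$ and the family $g(t)$.
\end{corollary}

\begin{proof}
On $O$, we have $V=k_N\lambda^{-2}$, and $\int_Ou\le3\lambda^N$ at all times. After a parabolic rescaling by $\lambda^{-1}$, the equations \eqref{eqs} have smooth coefficients there, with bounds independent of $\lambda$. We apply the interior parabolic estimates, up to the time at which the data are prescribed. On a fixed neighbourhood $Q'$ of $Q$, they give
\[
|\nabla^ju|\le C'\lambda^{N-n-j}=C'\lambda^{4-j}\quad(j=0,1,2),\qquad |\nabla h|\le C'\lambda^{-1}.
\]
Since $u>0$, Taylor's formula along geodesics gives Glaeser's inequality $|\nabla u|^2\le C'u\sup_{Q'}(u+|\nabla^2u|)$ on $Q$. This bounds the remaining term.
\end{proof}

\section{Local entropy and pseudolocality along the Ricci flow}\label{s3}

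We first extend Perelman's pointwise entropy identity to equations with a potential. Harnack quantities for heat equations with a potential on a fixed manifold go back to Li and Yau \cite{LY}.

\begin{lemma}\label{identity}
Let $g(t)$ be a Ricci flow, let $V$ be smooth, and let $\tau>0$ satisfy $\pa_t\tau=-1$. Suppose that $u=(4\pi\tau)^{-n/2}e^{-f}$ solves $(\Box^*+V)u=0$, and put
\begin{equation}\label{v}
P=\tau\big(2\Delta f-|\nabla f|^2+R\big)+f-n,\qquad v=(P+\tau V)u.
\end{equation}
Then
\[
(\Box^*+V)v=\Big(-2\tau\Big|\Ric+\nabla^2f-\frac g{2\tau}\Big|^2+2V-\tau\,\Box V\Big)u.
\]
\end{lemma}

\begin{proof}
Write $\pa_\tau=-\pa_t$ and $\cL=\pa_\tau-\Delta+2\langle\nabla f,\nabla\cdot\rangle$. Then $(\Box^*+V)(au)=u\,\cL a$ for every function $a$. The equation for $u$ reads
\[
\pa_\tau f=\Delta f-|\nabla f|^2+R-\frac n{2\tau}+V.
\]
When $V=0$, Perelman's identity \cite[Proposition~9.1]{Per} states that $\cL P=-2\tau|\Ric+\nabla^2f-g/2\tau|^2$. It is a pointwise computation, in which the equation is used only to substitute for $\pa_\tau f$. The additional term $V$ in $\pa_\tau f$ therefore gives
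\[
\cL P=-2\tau\Big|\Ric+\nabla^2f-\frac g{2\tau}\Big|^2+2\tau\Delta V-2\tau\langle\nabla f,\nabla V\rangle+V.
\]
On the other hand,
\[
\cL(\tau V)=V-\tau\pa_tV-\tau\Delta V+2\tau\langle\nabla f,\nabla V\rangle.
\]
When we add the two formulas, the terms containing $\langle\nabla f,\nabla V\rangle$ cancel, and the result follows.
\end{proof}

We will also use the following formula from \cite[\S10.1]{Per}. Let $a=b^2$, where $b$ is a compactly supported $C^1$ function. Integrating the term $2\tau au\,\Delta f$ by parts gives
\begin{equation}\label{parts}
\int av=\cW\big(g,b\sqrt u,\tau\big)+\int\big(a\log a-4\tau|\nabla b|^2+\tau Va\big)u.
\end{equation}

For complete flows of bounded curvature, an inequality of the following kind is due to Wang \cite{WanA}. Here nothing is assumed outside the balls $B_t(x_0,1)$.

\begin{proposition}\label{entropy}
There are constants $c,C>0$, depending only on $n$, with the following property. Let $g(t)$, $t\in[0,T]$, be a Ricci flow with $0<T\le c$. Suppose that the balls $B_t(x_0,1)$ are relatively compact and that $\Ric\le(n-1)/t$ on $B_t(x_0,\sqrt t)$ for $0<t\le T$. Then, for $0<\theta\le1$,
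\[
\mu\big(B_T(x_0,\tfrac14),g(T),\theta\big)\ge\mu\big(B_0(x_0,1),g(0),\theta+T\big)-C(\theta+T).
\]
\end{proposition}

\begin{proof}
In this proof, $C$ depends only on $n$. The constant $C'$ may also depend on the flow and on $\theta$, but not on the parameters $\lambda$ and $\kappa$ introduced below.

Take $\rho$ from Lemma~\ref{cutoff}(a) with $r=1$. Choose $\eta\in C_c^\infty(B_0(x_0,1))$ with $0\le\eta\le1$, $|\nabla\eta|\le8$ and $\eta=1$ on $B_0(x_0,1/2)$. Let $\cK\subset M$ be a compact set containing the supports of $\eta$ and of all the functions $\rho(\cdot,t)$. Let $\chi:M\to[0,1]$ be the square of a smooth compactly supported function, with $\chi=1$ near $\cK$.

By doubling a smooth compact domain, we embed a neighbourhood of $\supp\chi$ in a closed manifold $\widehat M$. We extend $g(t)$ from a neighbourhood of $\supp\chi$ to a smooth family of metrics on $\widehat M$, and we extend $\rho$, $\eta$ and $\chi$ by zero. We are then in the setting of \S\ref{s2}.

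Let $\varphi\in C_c^\infty(B_T(x_0,1/4))$ satisfy $\int\varphi^2=1$ at time $T$, and put $\tau=\theta+T-t$. For small $\lambda$, define $V$ by \eqref{V}, and let $h$ solve \eqref{eqs} with $h(\cdot,0)=\eta^2$. Then $h(\cdot,T)>0$ everywhere. If $c$ is small, Proposition~\ref{decay}(a) gives
\[
h(\cdot,T)\ge1-CT\ge\tfrac12\quad\text{on }\supp\varphi.
\]
Let $u$ solve \eqref{eqs} with
\[
u(\cdot,T)=\frac{\varphi^2}{h(\cdot,T)}+\kappa,
\]
where $\kappa>0$ is small, depending on $\lambda$. We write $o(1)$ for quantities that tend to $0$ as $\kappa\to0$ with $\lambda$ fixed. Since $\rho(\cdot,T)=1$ on $\supp\varphi$, Proposition~\ref{decay}(b) gives, at all times,
\begin{equation}\label{masses}
\int hu=1+o(1),\qquad \int u\le1+CT+o(1),\qquad \int\rho_\lambda^{-N}u\le3.
\end{equation}

Define $v$ by \eqref{v} near $\supp\chi$, where $g(t)$ is a Ricci flow. We claim that
\begin{equation}\label{integrated}
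\Big[\int\chi hv\Big]_0^T\ge\iint\chi hu\,(\tau\Box V-2V)-\iint\big(h\Delta\chi+2\langle\nabla\chi,\nabla h\rangle\big)v,
\end{equation}
where the term containing $\Box V$ is understood weakly. If $V$ and the data are smooth, this follows from Lemma~\ref{identity} by dropping the square. In general, approximate $V$ uniformly by smooth functions with bounded Lipschitz constants, and approximate $u(\cdot,T)$ in a H\"older space $C^{2,\alpha}$. By the Schauder estimates, the corresponding solutions converge uniformly, together with two spatial derivatives. The first derivatives of the potentials converge weakly. Hence \eqref{integrated} passes to the limit.

By \eqref{power}, we have $\tau\Box V-2V\ge-C\rho_\lambda^{-4}\ge-C\rho_\lambda^{-N}$. So by \eqref{masses}, the first integral on the right of \eqref{integrated} is at least $-CT$. To estimate the second, write
\[
v=\tau\Big(-2\Delta u+\frac{|\nabla u|^2}u+(R+V)u\Big)-u\log u-\big(n+\tfrac n2\log(4\pi\tau)\big)u.
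\]
Apply Corollary~\ref{pointwise} with $O=\widehat M\setminus\cK$ and $Q=\supp\nabla\chi$. It gives $|v|\le C'\lambda^2$ and $|\nabla h|\le C'\lambda^{-1}$ on $Q$. Therefore
\begin{equation}\label{mono}
\int\chi hv\,\Big|_{t=T}\ge\int\chi hv\,\Big|_{t=0}-CT-C'\lambda.
\end{equation}

We evaluate both sides using \eqref{parts} with $a=\chi h$. At time $T$, we have $a\log a\le0$ and $au=\varphi^2+\kappa b^2$, so that
\[
|\nabla\sqrt{au}|^2\le|\nabla\varphi|^2+\kappa|\nabla b|^2.
\]
Since $V\le k_N$ on $\supp\varphi$, it follows that
\[
\int\chi hv\,\Big|_{t=T}\le\cW(g(T),\varphi,\theta)+k_N\theta+o(1).
\]
At time $0$, we have $a=h=\eta^2$. The function $\eta\sqrt u$ is supported in $B_0(x_0,1)$, and its square has integral $1+o(1)$. Moreover $h\log h\ge h-1$, and $\int(1-h)u\le CT+o(1)$ by \eqref{masses}. Using also $|\nabla\eta|\le8$ and $V\ge0$, we obtain
\[
\int\chi hv\,\Big|_{t=0}\ge\mu\big(B_0(x_0,1),g(0),\theta+T\big)-C(\theta+T)-o(1).
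\]
Insert these two bounds in \eqref{mono}. Let $\kappa\to0$, then $\lambda\to0$, and take the infimum over $\varphi$.
\end{proof}

We can now prove Theorem~\ref{B}. The passage from entropy to curvature is a point-picking and blow-up argument, as in \cite{Per,WanB,HP}.

\begin{theorem}\label{pseudo}
For $n\ge2$ and $\alpha\in(0,1]$, there are $\delta,\varepsilon>0$ with the following property. Let $g(t)$, $t\in[0,T]$, be a Ricci flow on an $n$-manifold, possibly incomplete and of unbounded curvature. Suppose that $B_t(x_0,r)$ is relatively compact for each $t$, and that $B_0(x_0,r)$ is $\delta$-regular. Then
\[
|\Rm|\le\frac\alpha t\quad\text{on } B_t(x_0,r/8)\quad\text{for } 0<t\le\min(T,\varepsilon r^2).
\]
\end{theorem}

\begin{proof}
By scaling, we may take $r=1$. Given $A\ge16n$, put $\varepsilon=(8A)^{-2}$, and shorten the time interval so that $T\le\varepsilon$. On the compact set $D=\{d\le1/4\}$, consider
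\[
\sigma=\min\Big(\sqrt t,\ \frac{1/4-d}A\Big).
\]
This function is $A^{-1}$-Lipschitz in space, and $\sigma=\sqrt t$ on $\{d\le1/8\}$. It suffices to show that $\sigma^2|\Rm|<\alpha$ on $D$ when $A$ is large and $\delta$ is small.

If this is false, there is a sequence of counterexamples with $A\to\infty$ and $\delta\to0$. We omit the index. In each of them, $\sigma^2|\Rm|$ is continuous on $D$ and vanishes at $t=0$. Let $\bar t>0$ be the first time at which it takes the value $\alpha$, say at the point $\bar x$, and put $\bar\sigma=\sigma(\bar x,\bar t)>0$. Then
\begin{equation}\label{first}
\sigma^2|\Rm|\le1\quad\text{on } D\cap\{t\le\bar t\}.
\end{equation}

Let $t\le\bar t$ and $\sigma(x,t)>0$, and put $\ell=\sigma(x,t)/2$. We have $\sigma\ge\ell$ on both $B_t(x,\ell)$ and $B_t(x_0,\ell)$. By \eqref{first} and Lemma~\ref{dist}(b), we get $\pa_td\ge-8n/\sigma$. As $A\ge16n$, it follows that $\pa_t(\sigma^2)\le1$ for almost every such $t$. We integrate this inequality backward from $\bar t$, starting from the bound $\sigma(\cdot,\bar t)\ge\bar\sigma/2$ on the ball $U=B_{\bar t}(\bar x,A\bar\sigma/2)$. This gives
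\[
\sigma^2\ge\bar\sigma^2/8\quad\text{on } U\times[\bar t-\bar\sigma^2/8,\bar t].
\]
In particular, $U\subset B_t(x_0,1/4)$ at all these times.

Consider the rescaled flows $\tilde g(t)=\bar\sigma^{-2}g(\bar t+\bar\sigma^2t)$, for $t\in[-1/8,0]$. The set $U$ is a relatively compact $\tilde g(0)$-ball of radius $A/2$. On it, the rescaled curvature satisfies $|\Rm|\le8$, and $|\Rm|(\bar x,0)=\alpha$. By \eqref{first}, Proposition~\ref{entropy} applies to $g$ on $[0,t]$ for each $t\in(0,\bar t]$, once $A$ is large. We combine it with \eqref{lsi} and use $\bar\sigma^2\le\varepsilon$. For fixed $\theta>0$ and $t\in[-1/8,0]$, we obtain
\begin{equation}\label{almost}
\mu(U,\tilde g(t),\theta)\ge\log(1-\delta)-C(\theta+1)\varepsilon,
\end{equation}
and the right side tends to $0$ along the sequence.

Test \eqref{almost}, with $t=0$ and $\theta=1$, on a normalized cutoff function of $B_{\tilde g(0)}(\bar x,1)$. By the curvature bound and volume comparison, its entropy is at most $C+\log\Vol B_{\tilde g(0)}(\bar x,1)$. So these volumes are bounded below.

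By Shi's estimates and Hamilton's compactness theorem \cite[Appendices~D and~E]{KL}, a subsequence of the pointed flows converges smoothly to a complete flow $g_\infty(t)$, $t\in(-1/8,0]$, on a manifold $M_\infty$. The limit satisfies $|\Rm|\le8$, with $|\Rm|=\alpha$ at the base point at time $0$. Compactly supported test functions on $M_\infty$ can be transplanted to $U$. Thus \eqref{almost} gives $\mu(M_\infty,g_\infty(t),\theta)\ge0$ for all $t$ and $\theta$. By Lemma~\ref{rigid}, the limit is flat. This is a contradiction.
\end{proof}

The relative compactness of the balls at positive times cannot be omitted, as \cite[Example~3]{Top20} shows.

\section{Non-existence of complete Ricci flows}\label{s4}

From now on, $\delta$ and $\varepsilon$ are the constants of Theorem~\ref{pseudo} for $\alpha=1$. We say that a point $p$ is \emph{regular at scale $r$} if $B_{g_0}(p,r)$ is $\delta$-regular. It is then regular at all smaller scales.

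On a closed manifold with $R\ge K>0$, the Ricci flow becomes singular by time $n/2K$. The next theorem gives a similar conclusion when $R\ge K$ holds only on a region which the flow cannot remove, for topological reasons. Unlike the neckpinch constructions of \cite{Sim00,AK}, it uses no symmetry.

\begin{theorem}\label{lifespan}
There is a constant $\Lambda=\Lambda(n)$ with the following property. Let $(M^n,g_0)$ be complete, let $K>0$, and put $L=\Lambda/\sqrt K$. Suppose that there are a $1$-Lipschitz map $F_0:M\to\bbR^m$, with $1\le m\le n$, and a set $\Sigma\subset M$ such that:
\begin{enumerate}
\item[(i)] $R_{g_0}\ge K$ on $\{|F_0|<L\}$;
\item[(ii)] every $p\in\Sigma$ is regular at scale $L$ and satisfies $|F_0(p)|\ge L$;
\item[(iii)] every continuous map $F:M\to\bbR^m$ with $\langle F,F_0\rangle>0$ on $\Sigma$ has a zero.
\end{enumerate}
Then there is no complete Ricci flow on $[0,n/K]$ with initial metric $g_0$.
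\end{theorem}

When $m=1$, condition (iii) holds as soon as $F_0$ takes both signs on $\Sigma$, because $M$ is connected. This gives the following consequence.

\begin{corollary}\label{chain}
Let $(M,g_0)$ be complete, let $r:M\to\bbR$ be $1$-Lipschitz, and let $r_*>0$. Suppose that there are numbers $r_j\in\bbR$ and $K_j\to\infty$ such that $R_{g_0}\ge K_j$ on $\{|r-r_j|<\Lambda K_j^{-1/2}\}$. Suppose also that each of the two sets $\{\pm(r-r_j)\ge\Lambda K_j^{-1/2}\}$ contains a point that is regular at scale $r_*$. Then no complete Ricci flow starts from $g_0$.

In particular, no complete Ricci flow starts from a chain of unit three-spheres joined by cylindrical necks whose radii tend to zero and whose lengths are bounded below.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{lifespan} with $F_0=r-r_j$, taking for $\Sigma$ the two regular points. A complete flow on $[0,T]$ would then satisfy $T<n/K_j$ for all large $j$, which is impossible.

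For the chain, write $g_0=dr^2+h(r)^2g_{\bbS^2}$. Let $r_j$ be the middle of the $j$-th neck, and let $K_j=2h(r_j)^{-2}$. For the two regular points, take points on the equators of the two adjacent spheres.
\end{proof}

In the proof of Theorem~\ref{lifespan}, we follow the region $\{|F_0|<L\}$ by evolving $F_0$ with the heat equation. A related use of the heat equation, for closed one-forms on compact flows, appears in \cite{IK}.

\begin{proof}[Proof of Theorem~\ref{lifespan}]
By scaling, we may take $K=1$, so that $L=\Lambda$ is a large constant to be chosen. Suppose that $g(t)$, $t\in[0,n]$, is a complete Ricci flow starting from $g_0$. We may compose $F_0$ with the nearest-point projection onto the closed ball of radius $L$, since this preserves the hypotheses. Thus $|F_0|\le L$, with equality on $\Sigma$.

Choose a smooth map $F_1$ with $|F_1-F_0|\le1$, whose components have gradient of norm at most $2$. Solve the heat equation with initial and boundary values $F_1$ on an exhaustion of $M$, and pass to a limit. This gives a smooth map $F:M\times[0,n]\to\bbR^m$ with
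\[
\Box F=0,\qquad F(\cdot,0)=F_1,\qquad |F|\le L_1:=L+1.
\]

\emph{Step 1: $F$ has bounded gradient.} Let $w$ be a component of $F$. Along the Ricci flow, $\Box|\nabla w|^2=-2|\nabla^2w|^2$. So $Z=(7L_1^2+w^2)|\nabla w|^2$ satisfies
\begin{align*}
\Box Z&=-2(7L_1^2+w^2)|\nabla^2w|^2-2|\nabla w|^4-8w\,\nabla^2w(\nabla w,\nabla w)\\
&\le\Big(-2+\frac{8w^2}{7L_1^2+w^2}\Big)|\nabla w|^4\le-|\nabla w|^4\le-\frac{Z^2}{64L_1^4}.
\end{align*}
Initially $Z\le32L_1^2$. This bound persists, by Lemma~\ref{max} applied to $Z-32L_1^2$. Hence $|\nabla w|^2\le5$. The function $y=|F|^2$ therefore satisfies
\begin{equation}\label{y}
-10n\le\Box y\le0,\qquad |\nabla y|^2\le20ny.
\end{equation}

\emph{Step 2: $F(\cdot,n)$ has a zero.} Let $p\in\Sigma$. If $L$ is large, Theorem~\ref{pseudo} gives $|\Rm|\le1/t$ on $B_t(p,\sqrt t)$ for $0<t\le n$. So Lemma~\ref{cutoff}(a) provides a function $\rho$ centred at $p$, with $r=L/4$.

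Put $e=F_0(p)/L$. The function $\langle F,e\rangle+L_1$ is a nonnegative solution of the heat equation. At time $0$, it is at least $7L/4$ on $B_0(p,L/4)$. Since $\rho$ has compact support, the ordinary maximum principle gives
\[
\langle F,e\rangle+L_1\ge\frac{7L}4\Big(\rho-\frac{16C_0t}{L^2}\Big).
\]
As $\rho(p,n)=1$, we get $\langle F(p,n),e\rangle>0$ when $L$ is large. This holds for every $p\in\Sigma$. By (iii), there is a point $x_*\in M$ with $F(x_*,n)=0$.

\emph{Step 3: the scalar curvature blows up at $x_*$.} On the set $\{y<L^2/4,\ t<n\}$, define
\[
U=\frac n{n-t+y/(20n)},\qquad G_0=\frac{L^2}{(L^2/4-y)^2},\qquad G=24n^2(1+t)G_0.
\]
From \eqref{y}, we obtain $\Box U\le\frac3{2n}U^2$ and
\[
-\Box G_0\le\frac{20nL^2}{(L^2/4-y)^3}+\frac{30nL^4}{(L^2/4-y)^4}\le35n\,G_0^2,\qquad\text{so}\qquad -\Box G\le\frac3{2n}G^2-\frac G{n+1}.
\]
Thus $\phi=U-G$ satisfies
\begin{equation}\label{sub}
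\Box\phi-\frac2n\phi^2\le\frac2n\Big(2UG-\frac{U^2+G^2}4\Big)-\frac G{n+1}.
\end{equation}

We claim that the right side of \eqref{sub} is negative when $L$ is large. Let $C$ denote constants depending only on $n$. We have $G\le CL^{-2}$ where $y\le L^2/8$, and $U\le CL^{-2}$ where $y\ge L^2/8$. The bracket in \eqref{sub} can be positive only where $U\le8G$. At such points $U\le8\min(U,G)\le CL^{-2}$, so the bracket is at most $CL^{-2}G$. This proves the claim.

Since $\Box R=2|\Ric|^2\ge\frac2nR^2$, the difference $Z=\phi-R$ satisfies
\[
\Box Z\le\frac2n(\phi^2-R^2)=\frac4n\phi Z-\frac2nZ^2.
\]
At time $0$, the set $\{y<L^2/4\}$ is contained in $\{|F_0|<L\}$, so $\phi\le1\le R$ on it. Moreover, $Z$ tends to $-\infty$ at each point of $\{y=L^2/4\}$. Hence $\max(Z,0)$ extends by zero to a continuous function on $M\times[0,n)$. For $T'<n$, we have $\phi\le n/(n-T')$ on $[0,T']$, so Lemma~\ref{max} applies on that interval. We conclude that
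\[
R\ge U-G\quad\text{on }\{y<L^2/4,\ t<n\}.
\]

As $t\to n$, we have $y(x_*,t)\to0$. Thus $U(x_*,t)\to\infty$, while $G(x_*,t)$ stays bounded. So $R(x_*,t)\to\infty$, which contradicts the smoothness of the flow at $(x_*,n)$.
\end{proof}

It remains to construct the other metrics of Theorem~\ref{A}.

\begin{theorem}\label{examples}
Each of the following classes contains a smooth complete metric from which no complete Ricci flow starts.
\begin{enumerate}
\item[(a)] Metrics conformal and uniformly equivalent to any given complete metric $g$ on a noncompact manifold $M$ of dimension $n\ge3$.
\item[(b)] Metrics on $\bbR^n$, $n\ge3$, with $\inf R>0$ and curvature operator bounded below.
\item[(c)] Metrics on $\bbR^2\times\bbS^{n-2}$, $n\ge4$, with $\Ric>0$.
\item[(d)] Metrics on $\bbR^3\times\bbS^{n-3}$, $n\ge5$, with $\Ric\ge-1$ and $\inf_x\Vol B(x,1)>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
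(a) Choose a metric $\gamma=dr^2+h(r)^2g_{\bbS^{n-1}}$ on $\bbR^n$ with the following properties:
\begin{itemize}
\item $h=r$ on $[0,2\Lambda]$;
\item $h$ is constant on an interval $[r_0-3\Lambda,r_0+3\Lambda]$, and $R=2$ there;
\item $h'=1$ for large $r$.
\end{itemize}
In a suitable radial coordinate, $\gamma=e^{2\psi}g_{\rm eucl}$ with $\psi\in C_c^\infty(\bbR^n)$. Let $F_0$ be $(r-r_0)/2$, truncated so as to take values in $[-\Lambda,\Lambda]$. Let $\Sigma$ consist of the origin and one point far out in the Euclidean end. The hypotheses of Theorem~\ref{lifespan} hold with $K=1$. They still hold for any complete manifold containing a domain that is sufficiently $C^2$-close to a fixed large ball of $\gamma$, once $F_0$ is extended by the constant $\Lambda$.

Now take points $x_j\to\infty$ in $M$, with disjoint normal coordinate charts. Put $g_0=e^{2\psi(\cdot/s_j)}g$ in the $j$-th chart and $g_0=g$ elsewhere, where $s_j\to0$ sufficiently fast. Since $\psi$ is bounded, $g_0$ is uniformly equivalent to $g$, and so it is complete. For each $j$, Theorem~\ref{lifespan} applies with $K=s_j^{-2}$.

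\smallskip
(b) Fix a small $\eta>0$. Choose a smooth function $\omega:\bbR\to(-\infty,0]$ with $\omega=0$ on $(-\infty,1]$ and $|\omega'|+|\omega''|\le\eta$. We also require that, for each $j\ge1$, it be equal to $-j$ on some interval of length $2$, and to $0$ on a later interval of length $2$.

Consider $dr^2+h^2g_{\bbS^{n-1}}$ on $[0,\infty)\times\bbS^{n-1}$, with $h=e^{\omega(r)}$. Close it up at $r=0$ by a rotationally symmetric cap of nonnegative curvature and positive scalar curvature. Outside the cap, the curvature operator is diagonal, with sectional curvatures
\[
-\frac{h''}h\ge-2\eta,\qquad \frac{1-h'^2}{h^2}\ge1-\eta^2.
\]
So $\inf R>0$ when $\eta$ is small. Corollary~\ref{chain} applies, with the necks $\{\omega=-j\}$ and with regular points in the unit cylinders $\{\omega=0\}$.

\smallskip
For the last two cases, recall that the Ricci eigenvalues of $dr^2+f^2g_{\bbS^p}+h^2g_{\bbS^q}$ are
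\begin{equation}\label{ricci}
-p\frac{f''}f-q\frac{h''}h,\qquad -\frac{f''}f+(p-1)\frac{1-f'^2}{f^2}-q\frac{f'h'}{fh},\qquad -\frac{h''}h+(q-1)\frac{1-h'^2}{h^2}-p\frac{f'h'}{fh}.
\end{equation}

(c) We use a doubly warped product of the kind considered in \cite{Wei}. Take $p=1$ and $q=n-2\ge2$, and put
\[
f=r(1+r^2)^{-1/4},\qquad h=e^{\omega(\log r)},
\]
with $\omega$ as in (b). Then $h\le1$, and $h=1$ for $r\le1$. We compute
\[
-\frac{f''}f=\frac{6+r^2}{4(1+r^2)^2},\qquad 0<\frac{f'}f\le\frac1r,\qquad \Big|\frac{h'}h\Big|\le\frac\eta r,\qquad \Big|\frac{h''}h\Big|\le\frac{2\eta}{r^2}.
\]
For small $\eta$, the three eigenvalues \eqref{ricci} are therefore positive. On the annulus where $h=e^{-j}$, which has width at least $2$, we have $R\ge2e^{2j}$. On the annuli where $h=1$, the metric is the product of a unit sphere with a fixed surface of bounded geometry. So Corollary~\ref{chain} applies again.

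\smallskip
(d) Take $p=2$ and $q=n-3\ge2$. We first construct a model with $\Ric\ge0$. Let $f_1$ be a smooth, positive, increasing, concave function on $[0,\infty)$. We take $f_1''<0$ on $[1,2]$, and $f_1$ affine with positive slope on $[3,\infty)$. Let $h_1$ be smooth and convex, equal to $1$ on $[0,1]$, and affine with positive slope on $[2,\infty)$. We take $h_1''$ so small that
\[
q\,h_1''/h_1\le-2f_1''/f_1.
\]
For small $a,b>0$, put $h=bh_1$. Let $f$ be a concave increasing smoothing of $\min(r,af_1)$, equal to $r$ near $0$ and to $af_1$ on $[1/2,\infty)$.

On $\{r\le1\}$, the metric is a product with nonnegative curvature, and $R\ge2b^{-2}$. On $\{r\ge1\}$, the first eigenvalue in \eqref{ricci} is nonnegative by construction. In the other two, we have $f^{-2}\ge c(ar)^{-2}$ and $h^{-2}\ge c(br)^{-2}$, while the remaining terms are $O(r^{-2})$ uniformly in $a$ and $b$. So $\Ric\ge0$ when $a$ and $b$ are small. We fix $a$, and then fix $b$ so small that $\Lambda b\le f(1)$.

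Now rescale the model by factors $s_j\to0$, setting $f_j(r)=s_jf(r/s_j)$ and $h_j(r)=s_jh(r/s_j)$. On compact subsets of $(0,\infty)$, these functions converge smoothly to linear functions with positive slopes. Start from the product metric on $\bbR^3\times\bbS^q$, and let $(r,\vartheta)$ be polar coordinates on $\bbR^3$ centred at $(10j,0,0)$. For each $j$, replace the warping functions $(r,1)$ by $(f_j,h_j)$ on $\{r\le2\}$, and interpolate with a fixed cutoff function on $\{2\le r\le3\}$.

The resulting metric $g_0$ is complete. It has $\Ric\ge0$ on the sets $\{r\le2\}$, and uniformly bounded geometry outside the sets $\{r<1/4\}$. So its Ricci curvature is bounded below. Every unit ball contains a ball of radius $1/4$ lying in the region of bounded geometry, so the volumes of unit balls are bounded below.

For large $j$, we apply Theorem~\ref{lifespan} with $m=3$ and
\[
K=(bs_j)^{-2},\qquad L=\Lambda bs_j\le f_j(s_j),\qquad \Sigma=\{r=1\}.
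\]
We put $F_0=\min(f_j(r),L)\,\vartheta$ on $\{r\le1\}$, and $F_0=L\vartheta$ elsewhere. This map is $1$-Lipschitz on $\{r\le1\}$, because $0\le f_j'\le1$. By concavity, $f_i(r)\ge cr$ with $c>0$ independent of $i$, so the projection to $\bbR^3$ is Lipschitz for $g_0$. Since $L\to0$, the map $F_0$ is therefore $1$-Lipschitz everywhere when $j$ is large.

Condition (i) holds because $\{|F_0|<L\}\subset\{r<s_j\}$. Condition (ii) holds because $\Sigma$ lies in the region of bounded geometry. Condition (iii) follows from Brouwer's theorem, applied on the closed unit ball of $\bbR^3$ times a point of $\bbS^q$. Since $K\to\infty$ as $j\to\infty$, no complete Ricci flow starts from $g_0$. Multiplying $g_0$ by a large constant, we obtain $\Ric\ge-1$, and volume comparison preserves the lower bound on the volume of unit balls.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} S.~Angenent and D.~Knopf, \emph{An example of neckpinching for Ricci flow on $S^{n+1}$}, Math. Res. Lett. \textbf{11} (2004).

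\bibitem{BCRW} R.~Bamler, E.~Cabezas-Rivas and B.~Wilking, \emph{The Ricci flow under almost non-negative curvature conditions}, Invent. Math. \textbf{217} (2019).

\bibitem{CRW} E.~Cabezas-Rivas and B.~Wilking, \emph{How to produce a Ricci flow via Cheeger--Gromoll exhaustion}, J. Eur. Math. Soc. \textbf{17} (2015).

\bibitem{CTY} A.~Chau, L.-F.~Tam and C.~Yu, \emph{Pseudolocality for the Ricci flow and applications}, Canad. J. Math. \textbf{63} (2011).

\bibitem{Che} B.-L.~Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. \textbf{82} (2009).

\bibitem{CZ} B.-L.~Chen and X.-P.~Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. \textbf{74} (2006).

\bibitem{ChZ} L.~Cheng and Y.~Zhang, \emph{Pseudolocality and uniqueness of Ricci flow on almost Euclidean noncompact manifolds}, Ann. PDE (2025).

\bibitem{GT} G.~Giesen and P.~M.~Topping, \emph{Existence of Ricci flows of incomplete surfaces}, Comm. Partial Differential Equations \textbf{36} (2011).

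\bibitem{Hoc} R.~Hochard, \emph{Short-time existence of the Ricci flow on complete, non-collapsed $3$-manifolds with Ricci curvature bounded from below}, arXiv:1603.08726.

\bibitem{HP} S.~Huang and Z.~Peng, \emph{Pseudolocality and strong uniqueness for complete Ricci flows}, arXiv:2610.18364.

\bibitem{IK} T.~Ilmanen and D.~Knopf, \emph{A lower bound for the diameter of solutions to the Ricci flow with nonzero $H^1(M^n;\bbR)$}, Math. Res. Lett. \textbf{10} (2003).

\bibitem{KL} B.~Kleiner and J.~Lott, \emph{Notes on Perelman's papers}, Geom. Topol. \textbf{12} (2008).

\bibitem{KoL} H.~Koch and T.~Lamm, \emph{Geometric flows with rough initial data}, Asian J. Math. \textbf{16} (2012).

\bibitem{LY} P.~Li and S.-T.~Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. \textbf{156} (1986).

\bibitem{Per} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

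\bibitem{Roc} F.~Rochon, \emph{Polyhomog\'en\'eit\'e des m\'etriques asymptotiquement hyperboliques complexes le long du flot de Ricci}, J. Geom. Anal. \textbf{25} (2015).

\bibitem{Shi} W.-X.~Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. \textbf{30} (1989).

\bibitem{Sim00} M.~Simon, \emph{A class of Riemannian manifolds that pinch when evolved by Ricci flow}, Manuscripta Math. \textbf{101} (2000).

\bibitem{Sim02} M.~Simon, \emph{Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature}, Comm. Anal. Geom. \textbf{10} (2002).

\bibitem{Sim13} M.~Simon, \emph{Local smoothing results for the Ricci flow in dimensions two and three}, Geom. Topol. \textbf{17} (2013).

\bibitem{ST} M.~Simon and P.~M.~Topping, \emph{Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces}, Geom. Topol. \textbf{25} (2021).

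\bibitem{Top14} P.~M.~Topping, \emph{Ricci flows with unbounded curvature}, Proceedings of the International Congress of Mathematicians, Seoul, 2014; arXiv:1408.6866.

\bibitem{Top15} P.~M.~Topping, \emph{Uniqueness of instantaneously complete Ricci flows}, Geom. Topol. \textbf{19} (2015).

\bibitem{Top20} P.~M.~Topping, \emph{Ricci flow and Ricci limit spaces}, arXiv:1904.11375.

\bibitem{WanA} B.~Wang, \emph{The local entropy along Ricci flow. Part A: the no-local-collapsing theorems}, Camb. J. Math. \textbf{6} (2018).

\bibitem{WanB} B.~Wang, \emph{The local entropy along Ricci flow. Part B: the pseudo-locality theorems}, arXiv:2010.09981.

\bibitem{Wei} G.~Wei, \emph{Examples of complete manifolds of positive Ricci curvature with nilpotent isometry groups}, Bull. Amer. Math. Soc. \textbf{19} (1988).

\end{thebibliography}

\end{document}
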